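\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\bfR}{\mathbb{R}}
\newcommand{\bfZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diag}{diag}

\title[Smooth bellows]{Flexible surfaces and smooth bellows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
One of the oldest problems of surface theory is to decide how much of the shape of a
closed surface in space is fixed by its metric. Ovaloids are determined by it
\cite{CV1}. In general not even the metric together with the mean curvature suffices.
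Lawson and Tribuzy \cite{LawTri} showed that these data, if the mean curvature is not
constant, belong to at most two surfaces. Kamberov, Pedit and Pinkall \cite{KPP}
classified such pairs locally and asked for compact ones, which were found by Bobenko,
Hoffmann and Sageman-Furnas \cite{BHS}. This ambiguity is discrete, and a conjecture going
back to Euler says that the metric alone prevents a closed surface from moving
continuously. Connelly \cite{Con} disproved the conjecture for polyhedra. Sabitov
\cite{Sab1} then proved the {\em bellows theorem}: a flexing polyhedron keeps its volume
(see also \cite{CSW}). Smooth closed surfaces may have infinitesimal bendings \cite{CV2}
and non-discrete sets of isometric copies \cite{ST}. The closest result to ours is due to
Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ}, who construct uncountably many isometric
tight surfaces enclosing different volumes. These are not known to be joined by a flex.
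Although inflexibility of embedded surfaces had been announced in \cite{And}, the
existence of a smooth closed flexible surface is recorded as open in \cite{GQRZ}.

In this note we construct {\em smooth bellows}: $C^\infty$ embedded closed surfaces in
$\bfR^3$, of every genus, with a smooth isometric deformation which changes the enclosed
volume (Theorem~\ref{thm:main}). Thus the bellows theorem fails for smooth surfaces, and
with it Euler's conjecture and the claim of \cite{And}. The deformation takes place in a
small disc, and every closed embedded surface is a $C^1$-limit of bellows.

In Section~\ref{sec:theory} we write the Gauss--Codazzi equations on a disc as an evolution
from the boundary to the centre, in which the metric acts as a control. We have to steer a
whole circle of solutions from a plane back to a plane with one and the same control. In
Section~\ref{sec:sym} we use rotationally symmetric metrics to produce a solution which is
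not symmetric. Turning it gives a circle of solutions. This is a slide bending
\cite{Rem,Sab2}, and it cannot change any volume. In Section~\ref{sec:break} we therefore
break the symmetry of the metric. If the solution contains the harmonics $2,4,8,\dots,J$,
then the members of the circle, and their volumes, can be steered independently up to
frequency $J$ at a cost which is subexponential in $J$. In Section~\ref{sec:bellows} we use
this once to make the volume vary, and then infinitely often to remove the errors so
created.

Several tools are borrowed. Separation into harmonics is Cohn-Vossen's method \cite{CV2}.
Growing a solution out of zero by oscillating coefficients is familiar from non-uniqueness
in Cauchy problems \cite{CJS}. Our analytic norms are of the kind used in \cite{DR}.
Steering a continuum of states by Lie brackets is known as ensemble control \cite{ABS},
and linearizing along a specially chosen trajectory is Coron's return method \cite{Cor}.

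\section{Surface theory along parallels}\label{sec:theory}
We use polar coordinates $(e^{-t},\theta)$ on $\bfR^2$ and metrics
\begin{equation}\label{eqn:metric}
g=e^{-2t}(w^2dt^2+d\theta^2)\,,\qquad w^2=1+v^2(1+2\nu)\,,
\end{equation}
where $v=v(t)\in[0,1]$ and $\nu=\nu(t,\theta)$ is small. An isometric immersion $f$ has an
orthonormal frame with $df=e^{-t}(we_1dt+e_2d\theta)$ and $de_i=\sum_j\omega_{ij}e_j$, where
\[
\omega_{12}=-w_\theta dt-w^{-1}d\theta\,,\qquad \omega_{13}=a\,dt+b\,d\theta\,,\qquad
\omega_{23}=wb\,dt+n\,d\theta\,.
\]
The Gauss--Codazzi equations read
\begin{equation}\label{eqn:GC}
\begin{gathered}
an=wb^2-w_t/w^2-w_{\theta\theta}\,,\\
b_t=a_\theta+b-w_\theta n\,,\qquad wn_t=(w^2b)_\theta-a\,.
\end{gathered}
\end{equation}
The plane is $w=1$, $a=b=n=0$. All our coefficients will be $\pi$-periodic in $\theta$, so
all frequencies are even. We write $\av{\cdot}$ for the mean over $\theta$. A solution of
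\eqref{eqn:GC} is {\em closed} if its frame and immersion are $2\pi$-periodic. If this
holds on one parallel $t=\text{const}$, it holds on all.

Where $v>0$ we put $\mu=v'/v$, $w_0=\sqrt{1+v^2}$ and
\[
n=v(1/w_0+w_0x)\,,\qquad b=vy\,,\qquad U=(x,y)\,.
\]
For $\nu=0$, eliminating $a$ turns \eqref{eqn:GC} into
\begin{equation}\label{eqn:xy}
\begin{aligned}
x_t&=-2\mu x+y_\theta+Q\,,\\
y_t&=(1-\mu)y+\mu x_\theta-w_0^2Q_\theta\,,
\end{aligned}
\qquad\qquad Q=\frac{\mu x^2-y^2}{1+w_0^2x}\,.
\end{equation}
Here $U=0$ is a surface of revolution. For general $\nu$ there are further terms
$P_0+\partial_\theta P_1$. The $P_i$ are holomorphic functions of $U$ and
$\bnu=(\nu,\nu_\theta,\nu_{\theta\theta},\nu_t)$ near $0$, vanish for $\bnu=0$, and are
bounded by $C(1+|\mu|)$ uniformly in $v$. On the {\em mode}
$(x_k\cos k\theta,y_k\sin k\theta)$ the linear part of \eqref{eqn:xy} is
\begin{equation}\label{eqn:lin}
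x_k'=-2\mu x_k+ky_k\,,\qquad y_k'=(1-\mu)y_k-k\mu x_k\,.
\end{equation}
Let $\Phi_k(t,t')$ be its propagator, and $\Phi$ that of the whole linear part.

A second pair of variables is given by the curvature and torsion of the parallels:
\[
X=\tfrac12(n^2+w^{-2}-1)\,,\qquad \tau=b+\partial_\theta\arctan(wn)\,.
\]
From \eqref{eqn:GC} we get
\begin{equation}\label{eqn:Xtau}
\begin{aligned}
X_t&=n(w^2b)_\theta/w-b^2+w_{\theta\theta}/w\,,\\
\tau_t&=b-w_\theta n+\partial_\theta\,
\frac{(w^2b)_\theta+w^2n(wb^2-w_{\theta\theta})}{1+w^2n^2}\,.
\end{aligned}
\end{equation}
These equations do not contain $w_t$, so $X$ and $\tau$ are insensitive to rapid changes of
$v$. To work {\em in units of} $v_0$ means to divide $v,n,b,\tau$ by $v_0$ and $X$ by
$v_0^2$. For $v$ comparable to $v_0$ this turns \eqref{eqn:Xtau} into
\begin{equation}\label{eqn:model}
\begin{gathered}
X_t=-X_{\theta\theta}+n\tau_\theta+2n_\theta\tau-\tau^2\,,\qquad
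\tau_t=(1+\partial_\theta^2)(\tau-n_\theta)\,,\\
n=\sqrt{v^2(1+2\nu)+2X}\,,
\end{gathered}
\end{equation}
up to $v_0^2$ times bounded holomorphic functions of finitely many $\theta$-derivatives of
$X,\tau,\nu$. For $\nu=0$, in units of the current value of $v$,
\[
X=x+\tfrac12w_0^2x^2\,,\qquad \tau=y+(1+O(x))x_\theta\,.
\]
Thus passing between $U$ and $(X,\tau)$ costs one derivative, and \eqref{eqn:lin} becomes,
in any fixed units,
\begin{equation}\label{eqn:lin2}
X_k'=k^2X_k+kv\tau_k\,,\qquad \tau_k'=(1-k^2)(\tau_k+kX_k/v)\,.
\end{equation}

We consider families of solutions depending on a parameter $s\in\bfR/\pi\bfZ$.
{\em The functions $v$ and $\nu$ never depend on $s$.} We write
\[
U=\sum_{j,m\in2\bfZ}U_{jm}\,e^{ij(\theta-s)+im\theta}\,,\qquad
\|U\|_\sigma=\sum e^{\sigma(|j|+|m|)}|U_{jm}|\,.
\]
This is an algebra norm, and the {\em radius} $\sigma$ will stay in $[1,2]$. Let $\bar U$
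be the part with $m=0$ and $\tilde U=U-\bar U$. The family is {\em rotating} if
$\tilde U=0$. In the families we construct, $x$ and $\nu$ are even and $y$ is odd under
$(\theta,s)\mapsto(-\theta,-s)$, a symmetry which the equations preserve. Then $\bar U$ is
a sum of modes in the variable $\theta-s$, and we call $e^{\sigma k}|(x_k,y_k)|$ the
{\em level} of mode $k$.

\begin{Definition}
A smooth function $\mu$ on $[t_0,t_1]$ has {\em loss} $\eta$ and {\em cost} $B\geq1/\eta$ if
$\int(1+|\mu|)\leq B$ and
\[
|\Phi_k(t,t')|\leq Be^{k(\ell(t)-\ell(t'))}\qquad(k\geq0,\ t'\leq t)
\]
for a continuous nondecreasing function $\ell$ with $\ell(t_0)=0$ and $\ell(t_1)\leq\eta$.
\end{Definition}
Under concatenation, losses add and costs multiply.

\begin{Lemma}\label{lem:cauchy}
Let $\mu$ have loss $\eta$ and cost $B$, with $B$ larger than an absolute constant. If
$\|U_0\|_\sigma$ and $\sum_me^{\sigma|m|}\sup_t|\bnu_m|$ are at most $B^{-8}$, then there
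is a solution with $U(t_0)=U_0$ and $\|U(t)\|_{\sigma'}\leq B^{-4}$, where
$\sigma'=\sigma-2\eta$. It depends holomorphically on $(U_0,\bnu)$. For $\nu=0$,
\begin{gather*}
\|U(t)\|_{\sigma'}\leq2B\|U_0\|_\sigma\,,\qquad
\|\tilde U(t)\|_{\sigma'}\leq2B\|\tilde U_0\|_\sigma\,,\\
\|U(t)-\Phi(t,t_0)U_0\|_{\sigma'}\leq B^6\|U_0\|_\sigma^2\,.
\end{gather*}
\end{Lemma}
\begin{proof}
Put $\Lambda(t)=\int_{t_0}^t(1+|\mu|)$ and $\sigma(t)=\sigma-\ell(t)-\eta\Lambda(t)/B$. Then
\[
\tn{U}=\sum_{j,m}\sup_te^{\sigma(t)(|j|+|m|)}|U_{jm}(t)|
\]
is an algebra norm. Apart from its linear part, the equation consists of terms
$(1+|\mu|)(P+\partial_\theta P')$, where $P$ and $P'$ have norm at most
$C(\tn U^2+\tn\bnu)$ and Lipschitz constant at most $C(\tn U+\tn\bnu)$ in $U$. The
$\theta$-frequency of the index $(j,m)$ is at most $q=|j|+|m|$ in absolute value, and
\[
B\int_{t_0}^t(1+q)\,e^{-q\eta(\Lambda(t)-\Lambda(t'))/B}\,d\Lambda(t')\leq2B^3\,.
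\]
So the Duhamel integral has norm at most $2B^3(\tn P+\tn{P'})$, while
$\tn{\Phi U_0}\leq B\|U_0\|_\sigma$. Hence Duhamel's formula is a holomorphic contraction
of the ball $\tn U\leq B^{-4}$. For $\nu=0$ the estimates follow by comparing $U$ with $0$
and with the solution issuing from $\bar U_0$, which is rotating.
\end{proof}
The solution is smooth in $t$ by the equation. The same contraction on short intervals
shows that small solutions which are analytic in $\theta$ are unique.

The means $\av U$ cannot be steered. They are fixed by the closing condition.
\begin{Lemma}\label{lem:closed}
For a closed family with $\|U\|_\sigma$ small, at a time where $\nu=0$,
\[
|U_{00}|\leq C\|U\|_\sigma^2\,,\qquad
e^{2\sigma|m|}|U_{-m,m}|\leq C\|U\|_\sigma\|\tilde U\|_\sigma\quad(m\neq0)\,,
\]
with $C$ independent of $v$.
\end{Lemma}
\begin{proof}
Fix $s$. Along the parallel the frame $\mathcal F$ has Darboux vector $\Omega_0+\xi$, where
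$\Omega_0=(v,0,-1)/w_0$ is a unit vector and $\xi=v(w_0x,-y,0)$. Let $R_\theta$ be the
rotation by $\theta$ about $\Omega_0$ and let $\mathcal F(0)=I$. Then
\[
\mathcal F(\theta)R_\theta^{-1}=I+\Xi(\theta)\times{}+O(v^2\sup|U|^2)\,,\qquad
\Xi(\theta)=\int_0^\theta R_{\theta'}\xi\,d\theta'\,.
\]
By $\pi$-periodicity $\Xi(2\pi)=2\pi v^2\av x\Omega_0$. An integration by parts shows that
the $\Omega_0$-component of $\int_0^{2\pi}e_2\,d\theta$ is
$-2\pi v\av y+O(v^2\sup|U|^2)$. Hence a closed solution satisfies $\av U=\mathcal S(U)$,
where $\mathcal S$ is holomorphic on a ball of continuous $\pi$-periodic functions and
$|\mathcal S(U)|\leq C\sup|U|^2$. This gives the first estimate.

By averaging we may take $\mathcal S$ translation invariant. Apply the identity to
$\theta\mapsto U(\theta+s/2,s)$. It extends holomorphically to
$|\operatorname{Im}s|\leq2\sigma$. For $\bar U$ in place of $U$ the value of $\mathcal S$
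does not depend on $s$. So on this strip $\sum_mU_{-m,m}e^{ims}$ differs from a constant by
at most $C\|U\|_\sigma\|\tilde U\|_\sigma$.
\end{proof}

If $f:\bfR^2\to\bfR^3$ equals the standard inclusion outside a disc, the volume under it is
$V(f)=\int f_3\,df_1\wedge df_2$.
\begin{Lemma}\label{lem:volume}
Let such an $f$ be an isometric immersion of \eqref{eqn:metric} which is $C^1$-close to the
inclusion, commutes with the half-turn about the vertical axis, and has $w-1,n,b$ small.
Then, with a fixed sign,
\[
V(f)=\int e^{-3t}\big(\pm\pi\av n+\mathcal R(w-1,n,b)\big)\,dt\,.
\]
Here $\mathcal R$ is a smooth translation invariant function of three continuous
$\pi$-periodic functions of $\theta$, and it vanishes to second order at $0$.
\end{Lemma}
\begin{proof}
With $\lambda=\frac12(f_1df_2-f_2df_1)$, Stokes' theorem gives
\[
V(f)=\iint\big(\partial_tf_3\,\lambda(\partial_\theta)
-\partial_\theta f_3\,\lambda(\partial_t)\big)\,d\theta\,dt\,.
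\]
Any $\pi$-periodic functions $(w,n,b)$ near $(1,0,0)$ determine a framed curve of unit speed
up to a motion. Its monodromy over $\pi$ is a screw motion with angle near $\pi$, whose
axis depends smoothly on the data. Take this axis as the vertical one; for the parallels of
$f$ it is the vertical one. The inner integral is then $e^{-3t}$ times a smooth translation
invariant function of $(w,n,b)$. This function vanishes for $n=b=0$, so its linear part is
$c_1\av n+c_2\av b$. Constant $n$ gives a cone and $c_1=\pm\pi$. Constant $b$ gives a
helicoid and $c_2=0$.
\end{proof}

\section{Rotationally symmetric metrics}\label{sec:sym}
From now on $N$ is a large integer and
\[
\delta=e^{-10^4N},\quad \eps_N=e^{-N^{3/2}},\quad \eta=N^{-6},\quad K=N^8,\quad
J=2^p\in[N^4,2N^4)\,.
\]
We put $k_i=2^i$ for $1\leq i\leq p$. A quantity is {\em mild} if it is at most
$\exp((\log N)^C)$, and {\em moderate} if it is at most $\exp(N(\log N)^C)$, with $C$
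independent of $N$. We write $A\lesssim A'$ if $A/A'$ is mild, and $A\approx A'$ if also
$A'\lesssim A$. A product of $(\log N)^C$ uniformly mild factors is mild, and likewise for
moderate ones.

Each use of Lemma~\ref{lem:cauchy} lowers the radius by $2\eta$. Each $\theta$-derivative
lowers it by $\eta$ at the price of a factor $1/\eta$. For one value of $N$ there will be
$O(\log N)$ such losses in succession. They change the weights of frequencies up to $2J$
only by a bounded factor, and we drop $\sigma$ from the notation.

A {\em control} is a smooth function $\mu$ on a compact interval which equals $1$ near the
ends and each of whose derivatives is moderate (with $C$ depending on the order). Suppose
that on such an interval $\|U\|$ is small, $v\lesssim e^{-N^2/3}$, and $\nu$ is small with
moderate derivatives. Differentiating the equations, we see that
\begin{equation}\label{eqn:flat}
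\text{each derivative of $w-1,a,b,n$ is at most $e^{-N^2/3}$ times a moderate factor.}
\end{equation}
This includes derivatives of order $0$ and derivatives in $s$. In the rest of this section
$\nu=0$. We first show that the modes can be {\em aimed} independently.

\begin{Lemma}\label{lem:aim}
For each even $k\in[2,K]$ let a nonzero vector and a line in $\bfR^2$ be given. There is a
control of length between $1$ and $O(\log^2N)$, with $\frac12\leq\mu\leq2$, for which
\eqref{eqn:lin} carries each vector into its line. All $\Phi_k(t,t')^{\pm1}$ are mild,
uniformly in $k\geq0$.
\end{Lemma}
\begin{proof}
Write $\mu=e^{2\gamma}$, $dz=e^\gamma dt$, $\omega_k=\sqrt{k^2-1}$ and
$q=\frac12\gamma_z-\sinh\gamma$. By \eqref{eqn:lin} the function $\phi=e^{-t}v^2x_k$ solves
$\phi_{zz}+2q\phi_z+\omega_k^2\phi=0$. Hence
$\xi_k=e^{i\omega_kz+\int q\,dz}(\omega_k\phi+i\phi_z)$ solves
\begin{equation}\label{eqn:ZS}
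\partial_z\xi_k=q\,e^{2i\omega_kz}\,\bar\xi_k\,.
\end{equation}
Note that $\xi_k$ is a positive multiple, independent of $k$, of
$e^{i\omega_kz}(\omega_kx_k+ie^{-\gamma}(ky_k-x_k))$.

Fix $\chi\in C_c^\infty(0,1)$ with integral $1$ and a large constant $z_0$. Let
$\kappa=c/\log^2K$ with a small constant $c$. On $[0,z_0]$ take
\[
\gamma=\frac{\chi(z/z_0)}{z_0}\sum_{k\leq K}2\operatorname{Re}
\frac{c_ke^{-2i\omega_kz}}{-1-i\omega_k}\,,\qquad |c_k|\leq\kappa\,.
\]
Then $|\gamma|\leq C\kappa\log K$ and $|q|\leq C\kappa K$. The numbers $\pm\omega_k$ are at
least $2$ apart. Therefore $\hat q(\omega)=\int qe^{2i\omega z}dz$ satisfies
$|\hat q|\leq C\kappa$ on $\bfR$, and $|\hat q(\omega_k)-c_k|\leq\kappa/8$.

Consider the space of restrictions to $[0,z_0]$ of Fourier transforms of finite measures.
If $\xi$ has norm $1$ there, then $qe^{2i\omega z}\bar\xi$ has Fourier transform
$O(\kappa)$ and $L^2$-norm $O(\kappa K)$. Its primitive on $[0,z_0]$ is its convolution
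with $1_{[0,z_0]}$. Splitting the frequencies at $K^2$, we find that the primitive has norm
$O(\kappa\log K)$. Iteration of \eqref{eqn:ZS} thus bounds all its propagators and their
inverses by $2$, and gives
\[
\xi_k(z_0)=\xi_k(0)+\hat q(\omega_k)\bar\xi_k(0)+O(\kappa^2\log^2K)|\xi_k(0)|\,.
\]
Take $c_k=ir_k\xi_k(0)/\bar\xi_k(0)$ with $r_k\in[-\kappa,\kappa]$. The argument of
$\xi_k(z_0)/\xi_k(0)$ is then within $\kappa/4$ of $r_k$. By the Poincar\'e--Miranda theorem
\cite{Mir}, a continuous map of a cube has a zero if for each $k$ its $k$-th component has
opposite signs on the $k$-th pair of faces. So all these arguments can be prescribed
exactly in $[-\kappa/2,\kappa/2]$. A succession of $\lceil\pi/\kappa\rceil$ such controls
reaches any lines. On each of them all $\Phi_k^{\pm1}$ are bounded by an absolute constant.
\end{proof}

A {\em dip} of type $(\alpha,\beta,h)$ is a control along which $\log v$ falls by
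$\alpha N$ in time $\delta^{10}$, stays constant for time $h$, and rises by $\beta N$ in
time $\delta^{10}$, with $\int|\mu|\leq(\alpha+\beta)N+1$.
\begin{Lemma}\label{lem:dip}
\begin{enumerate}
\item If $L=\int|\mu|\leq300N$ on an interval of length at most $2N^{-20}$, then $\mu$ has
loss $\eta$ and cost $N^9e^{3L}$.
\item For a dip of type $(3,2,N^{-20})$ or $(2,3,N^{-20})$ and $2\leq k\leq K$, the singular
values of $\Phi_k$ across the dip are $\approx e^{(2\alpha-\beta)N}$ and
$\approx e^{(\alpha-2\beta)N}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{eqn:lin} the logarithmic derivative of $v^2(|x_k|+N^{-8}|y_k|)$ is at most
$1+|\mu|+k(N^8+N^{-8}|\mu|)$. This proves (1). For (2) use \eqref{eqn:lin2} in units of the
current $v$. The fall and the rise only change the units, so up to an error $\delta^8$ the
propagator is
\[
\diag(e^{-2\beta N},e^{-\beta N})\big(I+(e^h-1)A\big)\diag(e^{2\alpha N},e^{\alpha N})\,,
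\quad A=\begin{pmatrix}k^2&k\\k-k^3&1-k^2\end{pmatrix},
\]
where we used $A^2=A$. The lower left entry is the largest and has size
$\approx e^{(2\alpha-\beta)N}$. The determinant is $e^{3(\alpha-\beta)N+h}$.
\end{proof}
Modes $k>K$ need no attention across a control of loss $\eta$ and cost $e^{CN}$. Since the
radius is lowered by $2\eta$, the linear flow multiplies their levels by at most
$e^{CN-N^2}$.

\begin{Definition}
A closed family is {\em prepared for} $N$ at a time $t$ if $\mu=1$ and $\nu=0$ just before
$t$, and if at $t$ mode $2$ has level at least $e^{-N}\delta$ and
\[
v\leq e^{-N^2},\qquad \|U\|\leq e^N\delta\,,\qquad \|\tilde U\|\leq\eps_N^2\,.
\]
\end{Definition}

\begin{Lemma}\label{lem:start}
For large $N_0$ there is a smooth closed rotating family on $t\leq0$ which is the plane for
$t\leq-1$ and is prepared for $N_0$ at $t=0$, with radius at least $3/2$. Its non-planar
part consists of intervals satisfying \eqref{eqn:flat}, one for each $N\geq N_0$.
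\end{Lemma}
\begin{proof}
Stage $N$ consists of a dip of type $(2,3,N^{-20})$ followed by a rest, where $\mu=1$, of
length $N^{-2}$ or $2N^{-2}$. Stage $N+1$ ends where stage $N$ begins, and stage $N_0$ ends
at $t=0$ with $v=e^{-N_0^2}$. The total length is less than $1$, and
$v\lesssim e^{-N^2/3}$ on stage $N$. During a rest $|\Phi_k|\leq1$. So stage $N$ has cost
$e^{17N}$, and its linear propagator has norm $\lesssim e^N$.

During a rest the vectors of mode $2$ turn with angular speed between $1$ and $3$. Choose
the length of the rest so that the image of the most expanded direction of dip $N$ ends at
an angle at least $N^{-2}/2$ from the most contracted direction of dip $N-1$. By
Lemma~\ref{lem:dip}, a vector which enters dip $N$ at an angle at least $N^{-3}$ from the
contracted direction then has the same property at dip $N-1$. In between it grows by a
factor $\approx e^N$.

For $N_1>N_0$ take the linear solution of mode $2$ which enters stage $N_1$ in the expanded
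direction. Let $d_N$ be its size at the end of stage $N$, normalized by
$d_{N_0}=e^{-10^4N_0}$. Then $d_N\approx e^Nd_{N+1}$ and $d_N\leq e^{-10^4N}$. Solve
\eqref{eqn:xy} with the same initial value, starting at radius $2$, and let $E_N$ be the
norm of the difference at the end of stage $N$. If $E_{N+1}\leq d_{N+1}^{3/2}$, then
Lemma~\ref{lem:cauchy} gives
\[
E_N\lesssim e^Nd_{N+1}^{3/2}+e^{102N}d_{N+1}^2\lesssim e^{-N/2}d_N^{3/2}\,.
\]
Thus $E_N\leq d_N^{3/2}$ for all $N$. These bounds are uniform in $N_1$, so a subsequence
converges smoothly on every stage as $N_1\to\infty$. By \eqref{eqn:flat} the limit joins
the plane smoothly, and hence it is closed.
\end{proof}

Next we create harmonics.
\begin{Lemma}\label{lem:harm}
A family prepared for $N$ can be continued by a control of length between $1$ and
$O(\log^3N)$, along which $v$ exceeds its initial value by at most a mild factor,
$\|U\|\leq\delta^{1/2}$ and $\|\tilde U\|\leq\eps_N^{3/2}$. At the end $v$ has shrunk by at
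least the factor $e^{4N}$ and, in units of $v$,
\begin{equation}\label{eqn:marked}
\Big\|(X,\tau)-\delta\Big(\sum_{i=1}^pc_i\cos k_i(\theta-s),\,0\Big)\Big\|
\lesssim e^{-N/2}\delta\,,\qquad |c_i|\approx e^{-\sigma k_i}\,.
\end{equation}
A rotating family stays rotating.
\end{Lemma}
\begin{proof}
We use $O(\log N)$ controls of cost at most $e^{721N}$. So $\|\tilde U\|$ grows by a
moderate factor and is negligible below. Call $U$ {\em tuned to} a set $S$ of even numbers
in $[2,J]$ if the modes in $S$ have level $\approx\delta$ and the remainder of $U$ has norm
at most $e^{-N/2}\delta$.

{\em Claim.} If $\|U\|\leq d$ with $\delta\leq d\leq\delta^{3/4}$, and the modes in $S$ have
level at least $e^{110N}d^2$, then $U$ can be tuned to $S$.

Indeed, aim and then apply a dip of type $(3,2,N^{-20})$. This step has cost $e^{17N}$ and
multiplies $v$ by $\approx e^{-N}$. By Lemmas~\ref{lem:aim} and \ref{lem:dip} the linear
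flow can be made to multiply each mode $2\leq k\leq K$ by its own prescribed factor in
$[e^{-N},e^N]$, up to a mild factor. Modes $k>K$ are damped. The mean and the nonlinear
terms contribute $\lesssim e^{102N}d^2$, by Lemmas~\ref{lem:closed} and \ref{lem:cauchy}.
Perform $2\cdot10^4$ such steps, each time moving the levels in $S$ towards $\delta$ and
damping all others. This proves the claim. The mild factor in the resulting levels comes
from the last step only, so it does not accumulate.

First tune to $\{2\}$. Suppose that $U$ is tuned to $S=\{2,4,8,\dots,k\}$. Aim so that the
modes in $S$ have no $\tau$-component, up to $\lesssim\delta^2$. If $k=J$ we have
\eqref{eqn:marked}. Otherwise we add $2k$ to $S$. If mode $2k$ has level at least
$e^{111N}\delta^2$, the claim does this.

If not, put $R=e^{120N}$ and $h=e^{-N}$, and apply a dip of type $(120,120,h)$. The solution
exists by Lemma~\ref{lem:cauchy}. By \eqref{eqn:Xtau} the fall and the rise only change the
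units of $(X,\tau)$, up to errors $\delta^8$. At the bottom of the dip, in the units valid
there, $\|(X,\tau)\|\lesssim R^2\delta$, and $X^2$ has a mode $2k$ of level
$\approx R^4\delta^2$ coming from the square of mode $k$. The bottom has mild cost, so along
it $(X,\tau)$ changes by $\lesssim hR^2\delta$. There \eqref{eqn:model} holds with $v=1$, up
to errors $\lesssim e^{-2N^2}$. Mode $2k$ of $(X,\tau)$ starts at level
$\lesssim R^2e^{111N}\delta^2$ and is driven by terms $\lesssim R^4\delta^2$, so it stays
$\lesssim hR^4\delta^2$. Hence mode $2k$ of $n=1+X-\frac12X^2+O(X^3)$ has constant sign and
level $\approx R^4\delta^2$. By \eqref{eqn:model}, mode $2k$ of $\tau$ reaches the level
$\approx hR^4\delta^2$.

After the rise we therefore have $\|U\|\lesssim R\delta$, the modes in $S$ have level
$\gtrsim\delta$, and mode $2k$ has level $\gtrsim hR^3\delta^2=e^{119N}(R\delta)^2$. Now the
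claim applies.
\end{proof}

\section{Breaking the symmetry}\label{sec:break}
We work in fixed units on a short interval $[t_0,t_1]$. To include the volume among the
variables we write $\tau=\av\tau-(1+\partial_\theta^2)u_\theta$ and fix the mean of $u$ by
\begin{equation}\label{eqn:mean}
\av u(t)=\int_{t_0}^te^{3(t-t')}\big(\av n-v\big)\,dt'\,.
\end{equation}
Let $D=\partial_\theta^2+\partial_\theta^4$. Its eigenvalues $\lambda_k=k^4-k^2$ are
distinct for even $k\geq0$. On the invariant subspace $\av X=\av\tau=0$, the linear part of
\eqref{eqn:model} is
\[
A(v)=A_0-vE+v^{-1}F\,,\qquad E(X,u)=(Du,0)\,,\quad F(X,u)=(0,X)\,.
\]
Here $A_0$ acts on $X$ by $-\partial_\theta^2$, and on $u$ by $1+\partial_\theta^2$ except
that it multiplies constants by $3$. We will see that $\nu$ can push the state in the
directions
\[
Y_d(X,u)=(0,e^{im\theta}X^d)\,.
\]
The fields $E$ and $F$ preserve the symplectic form $\Omega=\av{X_1u_2-u_1X_2}$, and $Y_d$
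has the Hamiltonian $H_d=\av{e^{im\theta}X^{d+1}}/(d+1)$.

Fix an even $m$ with $0<|m|\leq J$. Let $\mathcal B_m$ be the space of pairs $(X,u)$ with
$\av X=0$ and with frequencies $m+j$, $|j|\leq J$. It carries the $\ell^1$-norm with weights
$e^{\sigma|j|}$. A functional on $\mathcal B_m$ is $\Omega(\psi,\cdot)$, where
$\psi=(\psi^X,\psi^u)$ has the opposite frequencies and $\av{\psi^u}=0$. Its norm is
$\max_je^{-\sigma|j|}|\psi(m+j)|$, where $\psi(k)=\av{e^{ik\theta}\psi}$.

Call $Z=(Z^X,Z^u)$ {\em marked} if $Z^X=\sum c_i\cos k_i\theta$ with
$|c_i|\approx e^{-\sigma k_i}$, and $Z^u$ is such a sum with coefficients
$\lesssim e^{-\sigma k_i}$. We let $E$ and $F$ act on functions of $(X,u)$ as derivations.
The next lemma is the heart of the construction.

\begin{Lemma}\label{lem:algebra}
If $Z$ is marked and $\psi$ has norm $1$, then there are $r,d\leq(\log N)^C$ and
$\Gamma_1,\dots,\Gamma_r\in\{E,F\}$ such that the differential of
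$\Gamma_1\cdots\Gamma_rH_d$ at $Z$ takes a value of modulus $\gtrsim1$ on $\psi$.
\end{Lemma}
\begin{proof}
Let $\varrho$ be the largest of these moduli. We have to show that
$\|\psi\|\lesssim\varrho$. Call a function {\em available} if it is a combination of the
$\Gamma_1\cdots\Gamma_rH_d$ with mild coefficients, plus a constant. Its differential at $Z$
in the direction $\psi$ is then $\lesssim\varrho$.

We have $[E,F]=D\diag(1,-1)$ and $[D^i\diag(1,-1),E]=2D^iE$. So $D^{i-1}E$ and
$D^i\diag(1,-1)$ are iterated commutators of length at most $2i$. The latter, applied to a
product $\av{e^{im\theta}X^e\,D^{i_1}X\cdots D^{i_a}X}$, gives $e$ times the product with one
factor $X$ replaced by $D^iX$, plus $a$ products which again have $a$ differentiated
factors. By induction on $a$, and by linearity, all functions
\begin{equation}\label{eqn:avail}
\Big\langle e^{im\theta}\prod_ap_a(D)X\Big\rangle\,,\qquad
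\Big\langle e^{im\theta}D^iu\prod_ap_a(D)X\Big\rangle\quad(i=1,2)
\end{equation}
are available; for the second kind start from $D^{i-1}EH_d$. Here the number and the degrees
of the polynomials $p_a$ are bounded by a fixed power of $\log N$, and their coefficients
are mild.

Let $\pi_i$ be the Lagrange polynomials for the nodes $\lambda_{k_1},\dots,\lambda_{k_p}$,
and put $T_i=\pi_i(D)X/c_i$. At $Z$ we have $T_i=\cos k_i\theta$; we refer to these values
as {\em the curve}. Give $T_i$ the weight $k_i$. Put $C_0=1$, $C_{k_i}=T_i$ and, for the
other even $j\leq2J$,
\[
C_j=2T_iC_{j-k_i}-C_{2k_i-j}\qquad(k_i<j\leq2k_i)\,.
\]
Then $C_j=\cos j\theta$ on the curve. As a polynomial in the $T_i$ it has weight at most
$j$, degree at most $p+1$ and mild coefficients. So $e^{-\sigma j}C_j$ may be used as a
factor in \eqref{eqn:avail}. In the following $0\leq j\leq J$.

(a) Let $\pi_0(D)=\prod_i(D-\lambda_{k_i})$, which annihilates $Z^X$. Differentiating
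$e^{-\sigma j}\av{e^{im\theta}C_jD^a\pi_0(D)X}$ for $a=0,1$, we get
\[
\Big|\sum_{k=m\pm j}\lambda_k^a\,\pi_0(\lambda_k)\,\psi^X(k)\Big|\lesssim\varrho e^{\sigma j}\,.
\]
Since $m\neq0$, the integers $\lambda_{m+j}$ and $\lambda_{m-j}$ differ for $j\neq0$. Hence
$|\psi^X(m\pm j)|\lesssim\varrho e^{\sigma j}$, unless $|m\pm j|$ is one of the $k_i$.

(b) For these exceptional frequencies we construct a polynomial $G$ in the $T_a$ with
$\partial G/\partial T_a=\delta_{ai}\cos j\theta$ on the curve. There is a combination $G_0$
of $C_{j+k_i}$ and $C_{|j-k_i|}$ whose $\theta$-derivative on the curve is
$\cos j\theta\,(\cos k_i\theta)'$. Write $C_j\,dT_i-dG_0=\sum_a\alpha_a\,dT_a$. Put $h_p=0$
and $h_{a-1}=\alpha_a+4T_ah_a$, and let
\[
G=G_0+\sum_{a<p}h_a\,(T_{a+1}-2T_a^2+1)\,.
\]
The brackets vanish on the curve. There $dG-C_j\,dT_i$ is a multiple of $dT_1$ which
annihilates the tangent, and so it is zero. Moreover $G$ has weight at most $j+k_i$, degree
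$O(p)$ and mild coefficients. Differentiating $e^{-\sigma(j+k_i)}\av{e^{im\theta}G}$ gives
\[
\Big|\sum_{k=m\pm j}\pi_i(\lambda_k)\,\psi^X(k)\Big|\lesssim\varrho e^{\sigma j}\,.
\]
If one of the numbers $|m\pm j|$ is $k_i$ and $j\neq0$, the other term either vanishes or
is covered by (a). Thus $\|\psi^X\|\lesssim\varrho$.

(c) Finally differentiate $e^{-\sigma j}\av{e^{im\theta}C_jD^au}$ for $a=1,2$. The terms in
which the derivative falls on $C_j$ pair $e^{im\theta}\pi_i(D)\psi^X$ with functions of mild
norm, so they are $\lesssim\varrho$. As in (a) we conclude that
$|\psi^u(k)|\lesssim\varrho e^{\sigma j}$ for $k=m\pm j\neq0$.
\end{proof}

Time runs only forward, so all these derivatives have to be realized along a single path.
The determinant count which achieves this is familiar from online learning \cite{APS}.
\begin{Lemma}\label{lem:path}
Let $Z$ be marked with $Z^u=0$. There is a step function $v$ on an interval of length at
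most $N^{-20}$, with values $1$, $1+J^{-4}$, $1+2J^{-4}$ and at most $J^3(\log N)^C$ jumps,
whose propagator $M(t)$ for $A(v)$ has the following property. There are at most $J^3$ times
$t^i$ and degrees $d_i\leq(\log N)^C$ such that, for every even $m$ with $0<|m|\leq J$, each
unit vector of $\mathcal B_m$ is a combination with mild coefficients of the projections
$y_i$ of the vectors $M(t^i)^{-1}Y_{d_i}(M(t^i)Z)$.
\end{Lemma}
\begin{proof}
On frequencies up to $2J$ we have $|A(v)|\leq CJ^4$. So there $M$ stays close to the
identity, and $MZ$ stays marked. Suppose that part of the path has been chosen, with
propagator $M_0$, and let $m$ and a unit functional $\psi$ be given. Put
\[
P(M)=\Omega\big(\psi,(MM_0)^{-1}Y_d(MM_0Z)\big)\,.
\]
The mixed derivative $\partial_{z_1}\cdots\partial_{z_r}$ of
$P(e^{z_r\Gamma_r}\cdots e^{z_1\Gamma_1})$ at $z=0$ is multilinear in the $\Gamma_a$. For
$\Gamma_a\in\{E,F\}$ it is the number considered in Lemma~\ref{lem:algebra}, for $M_0Z$ and
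the functional $\Omega(\psi,M_0^{-1}\cdot)$, because $E$ and $F$ are symplectic. Now $E$ and
$F$ are combinations, with coefficients $O(J^8)$, of the three permitted operators $A(v)$.
So the mixed derivative is $\gtrsim1$ for some $d$ and some word of length
$r\leq(\log N)^C$ in these operators.

The derivatives of order $r+1$ are mild near $z=0$. Hence, for a sufficiently small step
$\varsigma$ with $1/\varsigma$ mild, the mixed difference over $\{0,\varsigma\}^r$ is
$\gtrsim\varsigma^r$. So $|P|\geq c$ at some vertex of this cube, where $1/c$ is mild and
independent of $M_0$, $m$ and $\psi$. In other words, appending at most $r$ steps of length
$\varsigma$ yields a new vector $y$ with $|\Omega(\psi,y)|\geq c$.

Now use the corresponding Hermitian norms on the spaces $\mathcal B_m$, and put
$\mathcal G_m=I+c^{-2}\sum y_iy_i^*$. As long as $\sum|\Omega(\psi,y_i)|^2<c^2$ for some $m$
and some unit $\psi$, append steps as above. This multiplies $\det\mathcal G_m$ by at least
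$3/2$ and decreases no other determinant. While there are at most $J^3$ vectors, all
$\mathcal G_m$ have mild norm, so $\sum_m\log\det\mathcal G_m\leq J^2(\log N)^C$. The process
therefore stops after fewer than $J^3$ rounds. If $\varsigma$ was chosen small enough, the
total length is at most $N^{-20}$. At the end $\sum y_iy_i^*\geq c^2I$ for every $m$.
\end{proof}

\begin{Lemma}\label{lem:correct}
Let a closed family satisfy \eqref{eqn:marked} at the end $t_0$ of a control, with
$v_0=v(t_0)\leq e^{-N^2}$. Let $\|\tilde U\|\leq\eps$, where $\eps_N^2\leq\eps\leq\eps_N$.
Then there are a control on an interval $[t_0,t_1]$ of length at most $1$, a real function
$\nu$ which is even in $\theta$ and compactly supported in $(t_0,t_1)$, and a moderate
number $B_*$ such that:
\begin{enumerate}
\item on the interval $v_0/3\leq v\leq3v_0$, $\|U\|\lesssim\delta$ and
$\|\tilde U\|\leq B_*\eps$, and all derivatives of $\nu/\eps$ are moderate;
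\item at $t_1$ mode $2$ has level $\approx\delta$, and $\|\tilde U\|\leq B_*\eps^2$ once the
radius is lowered by a further $N^{-2}$;
\item the coefficient of $\cos2s$ in $v_0^{-1}\int_{t_0}^{t_1}e^{3(t_1-t)}\av n\,dt$ differs
from $\eps$ by at most $B_*\eps^2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We use units of $v_0$. Apply Lemma~\ref{lem:path} to $Z=(\sum c_i\cos k_i\theta,0)$ and put
$h=\delta^{1+\max d_i}$. At each time $t^i$ insert $d_i+1$ intervals of length $h$, on which
$v$ takes the values $v_{(a)}=1+aJ^{-4}$, $0\leq a\leq d_i$. Smooth the jumps and the two
ends on the scale $h$. This gives a control with $\int|\mu|\leq1$. Its cost is mild by
Lemma~\ref{lem:dip}. On frequencies up to $2J$ its linear propagator differs from $M$ by
$\lesssim\delta$.

We linearize in $(\tilde U(t_0),\nu)$ along the rotating solution issuing from
$\bar U(t_0)$, in the variables $(X,u,\av\tau)$. By Lemma~\ref{lem:cauchy} and Cauchy's
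estimates, the linearized propagator $S(t,t')$ is mild and differs from the linear one by
$\lesssim\delta$. By \eqref{eqn:model} and \eqref{eqn:mean}, the source term which $\nu$
contributes to the linearized equation is
\[
(\varphi\tau_\theta+2\varphi_\theta\tau,\ \varphi,\ 0)\,,\qquad
\varphi=\frac{v^2\nu}{\sqrt{v^2+2X}}\,,
\]
up to terms $\lesssim v_0^2\|\nu\|$.

Fix $m$ and $i$, and let $d=d_i$. Inverting a Vandermonde matrix in the numbers
$v_{(a)}^{-2}$, we find mild numbers $\gamma_a$ with
\[
\sum_{a=0}^d\gamma_av_{(a)}^2\big(v_{(a)}^2+2X\big)^{-1/2}=X^d+O(X^{d+1})\,,
\]
where the constant is mild. On the $a$-th interval inserted at $t^i$, let $\nu$ be
$\delta^{-d}\gamma_ae^{im\theta-\sigma|m|}$ times a bump function in $t$ of integral $1$.
Across these intervals the rotating solution and $S(t_1,t)$ vary by $\lesssim h$, by
\eqref{eqn:Xtau}. Both $h$ and $v_0^2$ are at most $\delta^{d+1}$. So Duhamel's formula and
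\eqref{eqn:marked} show that the linearized response at $t_1$ has index $m$ and equals
\[
e^{-\sigma|m|}M(t_1)M(t^i)^{-1}Y_d(M(t^i)Z)\,,
\]
with $Z$ evaluated at $\theta-s$, up to an error of norm $\lesssim e^{-N/2}$. On modes with
$\theta$-frequency between $2$ and $2J$, the linear change from $(X,u)$ to $U$ and its
inverse are mild. Its nonlinear part adds an error $\lesssim\delta$.

These errors are smaller than the inverse of any mild number. Hence, by
Lemma~\ref{lem:path}, we can prescribe exactly, in the linearized problem at $t_1$, all
coefficients $U_{jm}$ with
\begin{equation}\label{eqn:band}
|j|\leq J\,,\qquad 0<|m|\leq J\,,\qquad j+m\neq0\,,
\end{equation}
together with the coefficients of $e^{ims}$ in $\av u$ for $0<|m|\leq J$. We make the former
zero, cancelling the contribution of $\tilde U(t_0)$, and the latter equal to those of
$\eps\cos2s$. Each derivative of the required $\nu/\eps$ is moderate. The problem is
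invariant under complex conjugation and under $(\theta,s)\mapsto(-\theta,-s)$, so by
averaging we may take $\nu$ real and even.

By Lemma~\ref{lem:cauchy} and Cauchy's estimates, the true solution exists and differs from
its linearization by a moderate multiple of $\eps^2$. This proves (1), (3) and the assertion
on mode $2$. It also bounds the coefficients \eqref{eqn:band} as required in (2). Lowering
the radius by $N^{-2}$ multiplies all terms with $|j|>J$ or $|m|>J$ by at most
$e^{-N^2}\leq\eps$. There remain the terms with $j=-m$ and $|m|\leq J$. By
Lemma~\ref{lem:closed} they contribute at most
$CJ\|U\|\|\tilde U\|\leq\frac12\|\tilde U\|$, which can be absorbed.
\end{proof}

\section{Flexible surfaces and bellows}\label{sec:bellows}
\begin{Definition}
A {\em flex} of a closed surface $\Sigma$ is a smooth family of $C^\infty$ embeddings
$F_s:\Sigma\to\bfR^3$ which all induce the same metric. It is a {\em bellows} if the
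enclosed volume is not constant in $s$.
\end{Definition}
We can now assemble the pieces.
\begin{Theorem}\label{thm:main}
There is a smooth family of embeddings $f_s:\bfR^2\to\bfR^3$, $s\in\bfR/\pi\bfZ$, which all
induce the same metric, which equal the standard inclusion outside the unit disc, and for
which $V(f_s)$ is not constant. It can be chosen arbitrarily $C^\infty$-close to the
inclusion.

Consequently, for every smooth embedding $F$ of a closed surface in $\bfR^3$ and every open
disc in the surface, there is a bellows $F_s$ which equals $F$ outside the disc and is
arbitrarily $C^1$-close to $F$. On some interval of parameters the enclosed volume is
strictly monotone, so that these surfaces are pairwise non-congruent.
\end{Theorem}
\begin{proof}
Start with the family of Lemma~\ref{lem:start}. For $N=N_0,N_0+1,\dots$ continue it by
Lemma~\ref{lem:harm} and then by Lemma~\ref{lem:correct}, with
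\[
\eps=\eps_N^{5/4}\quad\text{for }N=N_0\,,\qquad \eps=\eps_N^{3/2}\quad\text{for }N>N_0\,.
\]
Since $B_*\eps^2\leq\eps_{N+1}^2$ and $3e^{-N^2-4N}\leq e^{-(N+1)^2}$, after round $N$ the
family is prepared for $N+1$. Round $N$ lowers the radius by at most $2N^{-2}$, so the
radius stays above $1$. Each round has length at least $1$. We thus obtain one metric
\eqref{eqn:metric}, and a circle of closed solutions of \eqref{eqn:GC}, on all of
$\bfR^2\setminus\{0\}$.

{\em Smoothness.} During round $N$ we have $t\leq N\log^4N$, so every power of $e^t$ is
moderate. By \eqref{eqn:flat}, all derivatives of $w-1,a,b,n$ vanish at the origin faster
than any power of $e^{-t}$. Let $\mathcal F_s$ be the frame of the solution with parameter
$s$ and $\mathcal F^0$ that of the plane, normalized to agree for $t\leq-1$. Put
$\mathcal A_s=\mathcal F_s(\mathcal F^0)^{-1}$. The $1$-form
$\mathcal A_s^{-1}d\mathcal A_s$ is the difference of the two connection forms, conjugated
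by $\mathcal F^0$. It therefore extends smoothly to $\bfR^2$, and so does $\mathcal A_s$.
With $\rho=e^{-t}$, the radial unit vector $e_\rho$ and the inclusion $\iota$, we have
\[
df_s=\mathcal A_s\big(d\iota+(w-1)\,e_\rho\,d\rho\big)\,.
\]
So $f_s$ is smooth on $\bfR^2$, jointly with $s$, and $f_s=\iota$ for $\rho\geq e$. It
induces the metric \eqref{eqn:metric}, which does not depend on $s$. By \eqref{eqn:flat} it
tends to $\iota$ in $C^\infty$ as $N_0\to\infty$, and so it is an embedding for large $N_0$.
It commutes with the half-turn because its data are $\pi$-periodic.

{\em Volume.} We compute the coefficient of $\cos2s$ in $V(f_s)$ from
Lemma~\ref{lem:volume}. Let $[t_0,t_1]$, $v_0$ and $\eps=\eps_{N_0}^{5/4}$ belong to the
first use of Lemma~\ref{lem:correct}. For $t\leq t_0$ the family is rotating and contributes
nothing. On $[t_0,t_1]$ the term $\av n$ contributes
\[
\pm\pi e^{-3t_1}v_0\,\eps\,(1+o(1))\,.
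\]
The remainder $\mathcal R$ does not depend on $s$ when $\tilde U=0$ and $\nu=0$, and its
differential is $O(v_0)$. So on $[t_0,t_1]$ it contributes a moderate multiple of
$e^{-3t_1}v_0^2\eps$, which is negligible since $v_0\leq e^{-N_0^2}$. In round $N>N_0$ we
have $v\lesssim v_0$, while $\tilde U$ and $\nu$ are bounded by moderate multiples of
$\eps_N^{3/2}$. These rounds contribute at most
\[
e^{-3t_1}v_0\sum_{N>N_0}\exp\big(N(\log N)^C-\tfrac32N^{3/2}\big)=o(e^{-3t_1}v_0\,\eps)\,.
\]
Hence $V(f_s)$ is not constant for large $N_0$. Rescaling gives the first assertion.

For the second, write $F$ near a point of the disc as a graph over its tangent plane.
Multiply the graph function by a cutoff which vanishes within distance $r$ of the point and
equals $1$ beyond $2r$. This changes $F$ by $O(r)$ in $C^1$ and creates a planar disc.
Replace this disc by a rescaled copy of $f_s$. The resulting maps $F_s$ are $C^1$-close to
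$F$, hence embeddings, and they induce the same metric. The volume they enclose is a
constant plus a nonzero multiple of $V(f_s)$. This is a smooth non-constant function of $s$,
so it is strictly monotone on some interval.
\end{proof}

\begin{Remark}
\begin{enumerate}
\item If $F$ already contains a planar disc, the approximation holds in $C^\infty$. In
particular every smooth convex surface with a planar face is a $C^\infty$-limit of bellows.
Several disjoint discs flex independently, so a single metric can carry a torus of
isometric embeddings of any given dimension.
\item The total mean curvature is constant along every flex \cite{AlmRiv}. Thus, of the two
classical invariants of a flexing polyhedron, total mean curvature and volume, exactly one
survives for smooth surfaces. The mean curvature function does change: by \cite{LawTri} no
three pairwise non-congruent members of our family share it.
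\item The change of volume which we obtain is extremely small. The Gauss curvature changes
sign infinitely often near the boundary and near the centre of the disc, and the surfaces
are not real analytic. Our method does not decide whether analytic bellows exist.
\end{enumerate}
\end{Remark}

\begin{thebibliography}{99}
\bibitem{APS} Y. Abbasi-Yadkori, D. P\'al and Cs. Szepesv\'ari.
{\em Improved algorithms for linear stochastic bandits\/}.
Adv. Neural Inf. Process. Syst. {\bf 24} (2011).
\bibitem{ABS} A. Agrachev, Yu. Baryshnikov and A. Sarychev.
{\em Ensemble controllability by Lie algebraic methods\/}.
ESAIM Control Optim. Calc. Var. {\bf 22} (2016), 921--938.
\bibitem{AlmRiv} F. Almgren and I. Rivin.
{\em The mean curvature integral is invariant under bending\/}.
Geom. Topol. Monogr. {\bf 1} (1998), 1--21.
\bibitem{And} M. T. Anderson. {\em Local rigidity of surfaces in space forms\/}.
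arXiv:0709.3202.
\bibitem{BHS} A. Bobenko, T. Hoffmann and A. Sageman-Furnas.
{\em Compact Bonnet pairs: isometric tori with the same curvatures\/}.
Publ. Math. IH\'ES {\bf 142} (2025), 241--293.
\bibitem{CV1} S. Cohn-Vossen. {\em Zwei S\"atze \"uber die Starrheit der Eifl\"achen\/}.
Nachr. Ges. Wiss. G\"ottingen (1927), 125--134.
\bibitem{CV2} S. Cohn-Vossen. {\em Unstarre geschlossene Fl\"achen\/}.
Math. Ann. {\bf 102} (1930), 10--29.
\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo.
{\em Non-uniqueness in hyperbolic Cauchy problems\/}.
Ann. of Math. {\bf 126} (1987), 495--524.
\bibitem{Con} R. Connelly. {\em A counterexample to the rigidity conjecture for polyhedra\/}.
Publ. Math. IH\'ES {\bf 47} (1977), 333--338.
\bibitem{CSW} R. Connelly, I. Sabitov and A. Walz. {\em The bellows conjecture\/}.
Beitr. Algebra Geom. {\bf 38} (1997), 1--10.
\bibitem{Cor} J.-M. Coron. {\em Control and Nonlinearity\/}. Amer. Math. Soc. 2007.
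\bibitem{DR} J. Duchon and R. Robert.
{\em Global vortex sheet solutions of Euler equations in the plane\/}.
J. Differential Equations {\bf 73} (1988), 215--224.
\bibitem{GQRZ} M. Ghomi, H. Qiu, M. Raffaelli and Y. Zhang.
{\em Nonrigidity of smooth tight surfaces\/}. arXiv:2611.17269.
\bibitem{KPP} G. Kamberov, F. Pedit and U. Pinkall.
{\em Bonnet pairs and isothermic surfaces\/}. Duke Math. J. {\bf 92} (1998), 637--644.
\bibitem{LawTri} H. B. Lawson and R. Tribuzy.
{\em On the mean curvature function for compact surfaces\/}.
J. Differential Geom. {\bf 16} (1981), 179--183.
\bibitem{Mir} C. Miranda. {\em Un'osservazione su un teorema di Brouwer\/}.
Boll. Un. Mat. Ital. (2) {\bf 3} (1940), 5--7.
\bibitem{Rem} E. Rembs. {\em \"Uber Gleitverbiegungen\/}.
Math. Ann. {\bf 111} (1935), 587--595.
\bibitem{ST} R. Sa Earp and E. Toubiana.
{\em Discrete and nondiscrete isometric deformations of surfaces in $\bfR^3$\/}.
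Siberian Math. J. {\bf 43} (2002), no.~4.
\bibitem{Sab1} I. Kh. Sabitov. {\em The volume as a metric invariant of polyhedra\/}.
Discrete Comput. Geom. {\bf 20} (1998), 405--425.
\bibitem{Sab2} I. Kh. Sabitov.
{\em Bendable surfaces without visible deformations of their shape\/}.
Math. Notes {\bf 110} (2021), 126--134.
\end{thebibliography}
\end{document}
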